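\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\newtheorem{lem2}{Lemma}[section]
\newtheorem{prop2}{Proposition}[section]
\newcommand{\E}{\operatorname{E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Tr}{\operatorname{tr}}

\begin{document}

\title{Optimal Volatility Estimation for an Arbitrary Continuous Martingale Observed with Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuous local martingale is observed at $n$ stopping times with additive noise. Nothing is assumed about its quadratic variation, which may be singular and may depend on the path. We show that one explicit quantity $\Gamma$, a minimum over partitions of the sample, measures how well the quadratic variation can be estimated. Under Gaussian noise the local minimax risk at every nondegenerate model lies between $c\E\Gamma$ and $C\sqrt{\log n}\,\E\Gamma$. The constants are universal, neither bound can be improved, and a single estimator attains the upper bound for all models at once. It follows that the familiar rate $n^{-1/4}$ holds over $L^p$ balls of volatilities if and only if $p>3$, while quadratic estimators need $p\ge4$. We find the exact minimax rate for $2<p\le3$ and the optimal exponent for multifractal prices. We also extend the rate $n^{-\alpha/(4\alpha+2)}$ for the volatility function to random, unbounded volatilities of any smoothness $\alpha>0$.
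\end{abstract}

\section{Introduction}

Suppose that we observe
\begin{equation}\label{model}
Y_i=X_{t_i}+\epsilon_i,\qquad i=1,\ldots,n,
\end{equation}
where $X$ is a continuous local martingale with $X_0=0$, the times $0=t_0<t_1<\dots<t_n$ are finite stopping times, and $\epsilon_i$ is centered microstructure noise of variance at most $\tau^2$. The object of interest is the quadratic variation $A=\langle X\rangle$. We call it the \emph{clock}, because $X$ is a Brownian motion run in the time $A$. If $A_t=\int_0^t\sigma_s^2ds$, then $A$ is the integrated volatility and $\sigma^2$ is the volatility function.

For $t_i=i/n$, constant $\sigma$ and Gaussian noise, the optimal rate is $n^{-1/4}$ and the optimal variance is $8\tau\sigma^3$ \cite{GJ}. The same rate is attained for stochastic volatility by multiscale, kernel and pre-averaging estimators \cite{Zh,BHLS,JLMPV}. Munk and Schmidt-Hieber \cite{MS} estimated a smooth deterministic function $\sigma^2$ and found that the noise again halves the exponent: $n$ noisy observations are worth $\sqrt n$ clean ones. Their result was extended to random volatility in \cite{HMS} and to time-changed L\'evy processes in \cite{Bu}. Rei\ss{} \cite{Re} identified the efficiency bound $8\tau\int\sigma^3$, which is nearly or exactly attained by the locally tuned estimators of \cite{JM,AB}. Endogenous sampling is studied in \cite{LZZ}, and robust filters are used for pre-averaging in \cite{DHS}.

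The rate theory in these papers concerns It\^o processes with locally bounded volatility. Absence of arbitrage imposes no such restriction, and in the multifractal price models of \cite{MFC,BDM} a volatility function does not even exist. To our knowledge, optimal rates under noise were not known for such models. In this paper we ask what the noise costs for a \emph{given}, completely arbitrary continuous martingale and sampling scheme.

\medskip\noindent
{\em Results:} Put $a_i=A_{t_i}-A_{t_{i-1}}$ and $a(B)=\sum_{i\in B}a_i$. The answer is
\begin{equation}\label{gamma}
\Gamma=\min_\pi\sum_{B\in\pi}\Big(a(B)^2+\frac{\tau^4}{|B|^2}\Big),
\end{equation}
where $\pi$ runs through the partitions of $\{1,\ldots,n\}$ into blocks of consecutive indices. For sub-Gaussian noise we construct an estimator, using only the data and $\tau$, such that in every model (\ref{model})
\[
\E\max_{i\le n}\big(\hat A_i-A_{t_i}\big)^2\le C\sqrt{\log n}\;\E\Gamma
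\]
(Theorem \ref{upper}). A variant needs only a finite noise variance. Conversely, take Gaussian noise and any model with $A_{t_n}\ge\tau^2/n$. Then every estimator has risk at least $c\E\Gamma$ at some model whose clock is within a factor two of the given one. For deterministic clocks this is the exact order of the local minimax risk. There are also models in which the factor $\sqrt{\log n}$ cannot be avoided (Theorem \ref{minimax}).

Optimal rates can now be found by evaluating (\ref{gamma}). If $\sigma$ ranges over a ball of $L^p$, the minimax rate is
\[
n^{-1/4}\quad(p>3),\qquad\qquad(\log n/n)^{(p-2)/(2p-2)}\quad(2<p\le3).
\]
For $p<4$, every estimator that is quadratic in the data misses this rate by a power of $n$ (Theorem \ref{lp}). If the clock is multifractal with $L^q$-spectrum $\kappa$, the rate is $n^{-s/2+o(1)}$, where $\kappa(2-s)=s$ (Theorem \ref{mf}). Thus the exponent $1/4$ is the best case of a general law. Finally, we obtain the rate of \cite{MS} for random $\sigma^2$ of any Sobolev smoothness $\alpha>0$, with no pointwise bounds on $\sigma$ and no smoothness of the noise level (Theorem \ref{spot}).

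Section \ref{sec.model} states the assumptions and reduces volatility estimation to a tracking problem. Section \ref{sec.pre} studies $\Gamma$. The estimators are given in Section \ref{sec.est}, with proofs in Appendix \ref{app.a}. Section \ref{sec.mm} contains the optimality results. The two classes of examples are treated in Section \ref{sec.ex} and Appendix \ref{app.b}.

\section{Discussion of Model (\ref{model})}\label{sec.model}

{\bf The price:} The process $X$ and the times $t_i$ live on a filtered space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. Both may depend on $n$. This covers every solution of $dX_t=\sigma(t,X_t)dW_t$ with measurable $\sigma$, vanishing or exploding volatility, singular time changes, and sampling triggered by the price. Jumps are not covered. For drift see Remark \ref{rem.prob}.

\medskip\noindent
{\bf The noise:} We take $\epsilon_i=f_i(\omega,U_i)$, where $U_1,\ldots,U_n$ and $\mathcal F_\infty$ are independent and $f_i$ is $\mathcal F_{t_i}\otimes\mathcal B(\mathbb R)$-measurable. The law of the noise may thus depend on the past of the price. We use three conditions of increasing strength:
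\begin{itemize}
\item[(V)] $\E(\epsilon_i\mid\mathcal F_\infty)=0$ and $\E(\epsilon_i^2\mid\mathcal F_\infty)\le\tau^2$;
\item[(S)] $\E(e^{u\epsilon_i}\mid\mathcal F_\infty)\le e^{u^2\tau^2/2}$ for all real $u$;
\item[(G)] the $\epsilon_i$ are i.i.d.\ $\mathcal N(0,\tau^2)$ and independent of $\mathcal F_\infty$.
\end{itemize}
The number $\tau>0$ is known. In (V) and (S) it is only an upper bound.

\medskip\noindent
{\bf Volatility and forecasting:} Let $H_0=0$ and let $H_i$ be any forecast of the price computed from $Y_1,\ldots,Y_{i-1}$. Our estimator is the total squared error saved by revising the forecast,
\begin{equation}\label{hatA}
\hat A_i=\sum_{j\le i}\big\{(Y_j-H_{j-1})^2-(Y_j-H_j)^2\big\}.
\end{equation}
Write $u_i=H_i-H_{i-1}$ for the revisions, and
\[
D_t=X_t-H_{\max\{i:\,t_i\le t\}},\qquad D_i^-=X_{t_i}-H_{i-1},\qquad D_i^+=X_{t_i}-H_i
\]
for the tracking errors.

\begin{lem}\label{ident}
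For all $i\le n$,
\[
\hat A_i-A_{t_i}=2\int_0^{t_i}D_{t-}\,dX_t+2\sum_{j\le i}u_j\epsilon_j-(D_i^+)^2 .
\]
\end{lem}

\begin{proof}
The $j$-th term of (\ref{hatA}) equals $(D_j^-)^2-(D_j^+)^2+2u_j\epsilon_j$. By It\^o's formula, $(D_j^-)^2-(D_{j-1}^+)^2=a_j+2\int_{t_{j-1}}^{t_j}D_{t-}dX_t$. Now sum over $j$.
\end{proof}

Apart from one boundary term, the error consists of martingales, however the forecasts are chosen. The amount of smoothing may therefore be selected from the data at every step without accumulating a bias. It remains to make $\int D^2dA+\tau^2\sum u_i^2$ small. Costs of this form are familiar from hedging with quadratic trading costs \cite{BSV}. Here the target is hidden and its clock is unknown.

\section{The Functional $\Gamma$ and Technical Preliminaries}\label{sec.pre}

Dividing the data by $\tau$ reduces everything to $\tau=1$. We use this normalization in all constructions, lemmas and proofs, and we assume $n\ge64$. Logarithms are natural. The constants $c,C>0$ are universal unless stated otherwise.

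\begin{defi}
For $K\ge1$ let $\ell_k=1+\log^+(K/k)$ and $v_k=\ell_k/k$, and put
\[
\Gamma_K=\min_\pi\sum_{B\in\pi}\big(a(B)^2+\tau^4v_{|B|}^2\big),
\]
so that $\Gamma_1=\Gamma$. The greedy partition $\pi_K$ is built from left to right by closing a block $B$ as soon as $a(B)\ge\tau^2v_{|B|}$. Its last block may be unfinished.
\end{defi}

Let $B^-$ be the block $B$ without its last index. For $B\in\pi_K$ we have $a(B^-)<v_{|B^-|}$ unless $B^-$ is empty. Partitions that balance mass against length in this way go back to Birman and Solomyak \cite{BS}.

\begin{lem}\label{gam}
\begin{itemize}
\item[(i)] $\Gamma_K\le4\sqrt{\log(eK)}\,\Gamma$ for $K\le n$.
\item[(ii)] $\Gamma_K\le3\sum_{B\in\pi_K}a(B)^2+v_n^2$. The last term can be omitted if $A_{t_n}\ge v_n$.
\item[(iii)] $\Gamma\ge A_{t_n}^{3/2}n^{-1/2}$.
\item[(iv)] Let $t_i=i/n$ and $\mu=dA$. For disjoint intervals $I\subset[0,1]$ with $n|I|\mu(I)\le1$ we have $\sum_I\mu(I)^2\le2\Gamma$.
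\end{itemize}
\end{lem}

\begin{proof}
Let $\pi$ be optimal in (\ref{gamma}) and have $J$ blocks.

(i) Put $r=\lceil\sqrt{\ell_1}\rceil$. If $J<r$, a single block gives $\Gamma_K\le r\Gamma$, since $v_n=1/n$. Otherwise merge consecutive blocks into groups $G$ of between $r$ and $2r$ blocks. By convexity, $a(G)^2\le2r\sum_{B\subset G}a(B)^2$ and $v_{|G|}^2\le\ell_1^2r^{-3}\sum_{B\subset G}|B|^{-2}$. Hence $\Gamma_K\le2r\Gamma$.

(ii) If no block is closed, $\pi_K$ consists of one block and $A_{t_n}<v_n$. Otherwise merge an unfinished block with its predecessor, and use $v_{|B|}\le a(B)$ for closed blocks.

(iii) By convexity, $\Gamma\ge A_{t_n}^2/J+J^3/n^2\ge(A_{t_n}^2/J)^{3/4}(J^3/n^2)^{1/4}$.

(iv) Identify blocks with time intervals. If $I$ contains a block $B\in\pi$, then $\mu(I)\le1/|B|$. Otherwise $I$ meets at most two blocks, and $\mu(I)^2\le2\sum_B\mu(I\cap B)^2$. Sum over $I$.
\end{proof}

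We shall also need the functions
\[
L(x)=1+\log^+(Kx),\qquad g(x)=\tfrac12\min\{1,x/L(x)\},\qquad\Phi(x)=x^2g(x),\qquad x\ge0.
\]
The functions $x/L(x)$ and $g(x)$ are nondecreasing, and $g(x)/x$ is nonincreasing. Moreover $\ell_k\le L(v_k)\le2\ell_k$. Hence, for $k\ge1$ and $\theta\ge1$,
\begin{equation}\label{phi}
\frac1{4k}\le g(v_k)\le\frac1{2k},\qquad
\theta^2\Phi(x)\le\Phi(\theta x)\le\theta^3\Phi(x),\qquad
xg(x)^2\le\Phi(x)\le x^2\wedge x^3.
\end{equation}
In particular, $\Phi(x+y)\le8\Phi(x)+8\Phi(y)$.

\section{Estimators and Rates of Convergence}\label{sec.est}

\subsection{Estimation of $A$}

Let $K$ be a power of two with $8\le K\le n$. For $j\le0$ put $t_j=a_j=Y_j=\epsilon_j=0$. The forecasts are built in three steps.

\emph{Local averages.} For dyadic $k$ with $k_0\le k\le K$ we compute an average $\bar Y_{i,k}$ of $Y_{i-k},\ldots,Y_{i-1}$. Under (S) it is the arithmetic mean, and $k_0=1$. Under (V) it is a median of means \cite{NY}. We split the window into $b_k$ equal parts, where $b_k$ is the least power of two with $b_k\ge8\ell_k$, and take the lower median of their means. In this case $k_0$ is the least power of two with $b_{k_0}\le k_0$, so that $k_0\le16\log(eK)$.

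\emph{Choice of scale.} Start from $\bar Y_{i,K}$ and project successively onto the intervals
\[
\big[\bar Y_{i,k}-24\sqrt{v_k},\ \bar Y_{i,k}+24\sqrt{v_k}\big],\qquad k=K,K/2,\ldots,k_0.
\]
Call the result $F_i$. This is a variant of the rules of \cite{Le,GN}.

\emph{Tracking.} Move towards $F_i$ at a speed that depends on the distance:
\begin{equation}\label{track}
H_i=H_{i-1}+g\big((F_i-H_{i-1})^2\big)\,(F_i-H_{i-1}).
\end{equation}
Then define $\hat A_i$ by (\ref{hatA}). The estimator does not use the times $t_i$. It can be computed online in $O(n\log^2n)$ operations.

\begin{thm}[Risk of $\hat A$]\label{upper}
Assume model (\ref{model}) with (S) or (V). Then
\begin{equation}\label{oracle}
\E\max_{i\le n}(\hat A_i-A_{t_i})^2\le C\Big(\E\Gamma_K+\frac{n\tau^4}{K^3}+\frac{(k_0-1)^3}{\tau^2}\E\sum_{i\le n}a_i^3\Big).
\end{equation}
In particular, under (S) and with $n/2<K\le n$,
\begin{equation}\label{univ}
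\E\max_{i\le n}(\hat A_i-A_{t_i})^2\le C\sqrt{\log n}\;\E\Gamma.
\end{equation}
\end{thm}

The proof is in Appendix \ref{app.a}. We have not tried to optimize the constants.

\begin{rem}\label{rem.prob}
No moments of $A$ are needed. The value of $\Gamma$ for the clock stopped at time $t$ is continuous, nondecreasing and adapted in $t$. Stopping $X$ when it reaches $\gamma$ turns (\ref{univ}) into
\[
\PP\big(\max_i|\hat A_i-A_{t_i}|>x,\ \Gamma<\gamma\big)\le C\sqrt{\log n}\;\gamma/x^2.
\]
Rates in probability are preserved by a fixed equivalent change of measure on $\mathcal F_\infty$. By \cite{DS} they therefore hold for every continuous price process that admits no free lunch with vanishing risk.
\end{rem}

\begin{rem}
Efficiency in regular models need not be given up. Let $t_i=i/n$ and $K\asymp\sqrt n$, and project the spectral estimator $T_n$ of \cite{AB} onto the interval with center $\hat A_n$ and radius $(\log n/n)^{1/4}$. By Lemma \ref{gam}(iii), the squared radius is $O(\sqrt{\log n}\,\Gamma)$ for any fixed $X$ with $A_1>0$. If $X$ and the noise satisfy the assumptions of \cite{AB}, both estimators are $n^{1/4}$-consistent (for $\hat A_n$, localize and use Theorem \ref{lp}). The projection then equals $T_n$ with probability tending to one.
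\end{rem}

\subsection{Estimation of $\sigma^2$}

Let $t_i=i/n$ and $dA=\sigma^2dt$. Take $\sqrt n/2<K\le\sqrt n$ and interpolate $\hat A$ linearly. As in \cite{MS}, we use the basis $\psi_0=1$, $\psi_k(t)=\sqrt2\cos(k\pi t)$, and set
\[
\hat\sigma_N^2=\sum_{k=0}^N\psi_k\int_0^1\psi_k\,d\hat A.
\]

\begin{thm}[MISE of $\hat\sigma_N^2$]\label{spot}
Assume (V) and $\int_0^1\sigma^4dt\le Q$ a.s. For $1\le N\le\sqrt n$,
\[
\E\|\hat\sigma_N^2-\sigma^2\|_2^2\le\E\sum_{k>N}\langle\sigma^2,\psi_k\rangle^2+C_{Q,\tau}\,Nn^{-1/2}.
\]
If also $\E\sum_kk^{2\alpha}\langle\sigma^2,\psi_k\rangle^2\le Q$ for some $\alpha>0$, then $N\asymp n^{1/(4\alpha+2)}$ gives the bound $O(n^{-\alpha/(2\alpha+1)})$.
\end{thm}

\begin{rem}
In \cite{MS} this bound is obtained for deterministic $\sigma^2$, bounded above and away from zero, with $\alpha>3/4$, and for noise with four moments whose variance has smoothness above $5/4$. It is shown there to be minimax for integer $\alpha$. The estimator of \cite{HMS} allows random volatility and adapts to the smoothness. It requires continuous $\sigma^2$ and all moments of the noise, and it loses a logarithm.
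\end{rem}

\section{Minimax}\label{sec.mm}

Assume (G) and fix a model. Let $\mathcal U(X)$ consist of all continuous local martingales $X'$ with $X_0'=0$, defined on extensions of the filtered space and observed at the same times, whose clock satisfies $dA\le dA'\le2\,dA$. The local minimax risk is
\[
\mathcal R(X)=\inf_T\sup_{X'\in\mathcal U(X)}\E(T-A'_{t_n})^2.
\]
Here $T$ is any function of the observations of $X'$ and their times. It may be tailored to the given model.

\begin{thm}[Local minimax risk]\label{minimax}
\begin{itemize}
\item[(i)] For every model,
\[
c\,(\E\Gamma-\tau^4n^{-2})\le\mathcal R(X)\le C\sqrt{\log n}\;\E\Gamma.
\]
The term $\tau^4n^{-2}$ can be omitted if $A_{t_n}\ge\tau^2/n$ a.s.
\item[(ii)] If $a_1,\ldots,a_n$ are deterministic, then $\mathcal R(X)\le C\,\Gamma$.
\item[(iii)] For every $n$ there is a model with bounded clock in which $\E(T-A_{t_n})^2\ge c\sqrt{\log n}\,\E\Gamma$ for every estimator $T$.
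\end{itemize}
\end{thm}

The proof uses two lemmas. In the first, the $t_i$ are deterministic and $\mu$ is a finite measure on $(0,t_n]$. We write $\PP_\mu$ for the law of $(W_{\mu(0,t_i]}+\epsilon_i)_{i\le n}$, where $W$ is a Brownian motion.

\begin{lem}\label{kl}
Let $h\ge0$ be bounded and vanish outside finitely many disjoint intervals $I=(r,s]$. Then
\[
\KL(\PP_{(1+h)\mu}\,\|\,\PP_\mu)\le\frac14\sum_I\big(\sup_Ih\big)^2\Big(1+\sum_{r<t_i<s}\mu(r,t_i]\Big).
\]
\end{lem}

\begin{proof}
Define $M:L^2(\mu)\to\mathbb R^n$ by $(Mf)_i=\int_{(0,t_i]}f\,d\mu$. The two covariance matrices are $\Sigma=\mathrm{Id}+MM^*$ and $\Sigma+MhM^*$, and $R=\Sigma^{-1/2}M$ is a contraction. Since $x-\log(1+x)\le x^2/2$ for $x\ge0$, we have in Hilbert--Schmidt norm
\[
4\KL\le\|RhR^*\|^2\le\|Rh\|^2\le\sum_I\big(\sup_Ih\big)^2\|R1_I\|^2.
\]
Let $s_1\ge s_2\ge\cdots$ be the singular values of $M_I=M1_I$. As $\Sigma\ge\mathrm{Id}+M_IM_I^*$,
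\[
\|R1_I\|^2=\Tr(\Sigma^{-1}M_IM_I^*)\le\sum_j\frac{s_j^2}{1+s_j^2}\le1+\sum_{j\ge2}s_j^2.
\]
The rows of $M_I$ with $t_i\ge s$ coincide, so they form an operator of rank at most one. Hence $\sum_{j\ge2}s_j^2$ is at most the sum of the squared norms of the other rows, which is $\sum_{r<t_i<s}\mu(r,t_i]$.
\end{proof}

The second lemma shows that a martingale can hide volatility in an excursion. It uses the mixture argument of signal detection \cite{IS}.

\begin{lem}\label{burst}
Let $t_i=i/n$, let $k\le\sqrt n$ be a positive integer, and put $\Lambda=\frac14\log n$ and $d=\Lambda/k$. There is a model in which $\sigma^2\le2dn/k$, $\sigma$ vanishes outside one random block of $k$ indices, and $\E(T-A_1)^2\ge cd^2$ for every $T$.
\end{lem}

\begin{proof}
With probability $1/2$ let $X\equiv0$. Otherwise choose one of $J=\lfloor n/k\rfloor$ disjoint blocks of length $k$ uniformly at random. Let $\tilde A$ increase linearly from $0$ to $2d$ over this block and be constant elsewhere. Put $X_t=W_{\tilde A_t\wedge\varrho}$, where $\varrho$ is the first zero of $W$ after time $d$.

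By scaling, the event $G=\{\varrho\le2d,\ \sup_{[0,\varrho]}W^2\le d\}$ has a universal probability $p_0>0$. In the second case and on $G$, we have $A_1\ge d$, the vector $x=(X_{t_i})$ is supported in the chosen block, and $|x|^2\le\Lambda$. Let $\mathbb Q$ be the corresponding conditional law of the data, and let $x'$ be an independent copy of $x$ under the same conditioning. Then
\[
\chi^2(\mathbb Q,\PP_0)=\E e^{\langle x,x'\rangle}-1\le e^\Lambda/J\le1.
\]
The total variation distance is therefore at most $1/2$, and the risk is at least
\[
\frac{p_0}2\,\frac{d^2}4\big\{\PP_0(T\ge d/2)+\mathbb Q(T<d/2)\big\}\ge\frac{p_0d^2}{16}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimax}]
(i) The upper bound follows from (\ref{univ}), because $\Gamma$ grows by at most a factor $4$ on $\mathcal U(X)$.

For the lower bound we need a perturbation of the clock that does not anticipate. The blocks of $\pi_1$ correspond to time intervals $(r,s]$ whose endpoints are stopping times. On such an interval put $\beta_t=A_t-A_r$, and put $\beta_t=0$ after $t_n$. Let $S_t=2\int_0^t\beta\,dA$. This is the sum of the squared masses that the blocks have collected by time $t$. In particular $\beta_t^2\le S_t$ and $S_{t_n}=\sum_{B\in\pi_1}a(B)^2$. For $m\in\mathbb Z$ define
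\[
h_t^m=2^{-m}\beta_t\,1\{4^{m-1}<S_t\le4^m\}.
\]
These processes are predictable, take values in $[0,1]$ and have disjoint supports. Take independent fair bits $\omega_m\in\{0,1\}$ and a Brownian motion $W$, independent of everything else, and set
\[
\tilde A_t=\frac12\int_0^t\Big(1+\sum_m\omega_mh^m\Big)dA,\qquad X_t'=X_t+W_{\tilde A_t}.
\]
In the filtration enlarged by the bits and by the past of $W_{\tilde A}$, the two summands are orthogonal local martingales. Hence $A'=A+\tilde A$ and $X'\in\mathcal U(X)$.

Condition on $\mathcal F_\infty$ and suppose that $4^m\le S_{t_n}<4^{m+1}$. Condition also on all bits except $\omega_m$. After subtracting $X_{t_i}$, the data have law $\PP_\mu$ or $\PP_{(1+h^m)\mu}$, where $\mu\le dA$. Apply Lemma \ref{kl} to the blocks of $\pi_1$. Each inner sum is at most $|B^-|\,a(B^-)\le1$. By the description of $S$, we have $\sum_B(\sup_Bh^m)^2\le4^{-m}4^m=1$. So $\KL\le1/2$, and by Pinsker's inequality the total variation distance is at most $1/2$. The two values of $A'_{t_n}$ differ by
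\[
\frac12\int h^mdA=\frac{2^{-m}}4\,(4^m-4^{m-1})\ge\frac3{32}\sqrt{S_{t_n}}.
\]
The conditional risk of any $T$ is thus at least $cS_{t_n}$. Take expectations and use Lemma \ref{gam}(ii).

(ii) is proved in Appendix \ref{app.a}.

(iii) Use Lemma \ref{burst} with $k=\lfloor\sqrt n\rfloor$. Cut the active block into $r=\lceil\sqrt\Lambda\rceil$ nearly equal parts, and extend the outer parts to the ends of the sample. This gives $\Gamma\le C(d^2/r+r^3/k^2)\le Cd^2/\sqrt\Lambda$.
\end{proof}

\begin{rem}
The clock in (iii) depends on the path. We do not know whether a single estimator attains $C\,\Gamma$ for all deterministic clocks simultaneously.
\end{rem}

\section{Examples}\label{sec.ex}

In this section $t_i=i/n$ and $\tau$ is fixed. Constants may depend on $\tau$ and on the class of models.

\medskip\noindent
{\bf Unbounded volatility:} For $p>2$ and $Q>0$, let $\mathcal M_p$ be the class of models with $dA=\sigma^2dt$ and $\int_0^1|\sigma|^pdt\le Q$ a.s. Put
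\[
r_n=\begin{cases}n^{-1/4},&p>3,\\ (\log n/n)^{(p-2)/(2p-2)},&2<p\le3.\end{cases}
\]

\begin{thm}[$L^p$ balls]\label{lp}
\begin{itemize}
\item[(i)] Under (V) and with $\sqrt n/2<K\le\sqrt n$, we have $\sup_{\mathcal M_p}\E\max_i(\hat A_i-A_{t_i})^2\le Cr_n^2$.
\item[(ii)] Under (G), $\inf_T\sup_{\mathcal M_p}\E(T-A_1)^2\ge cr_n^2$ for large $n$.
\item[(iii)] Assume (G) and $p<4$. If $T$ is a polynomial of degree at most two in $Y_1,\ldots,Y_n$, its maximal risk over the deterministic clocks in $\mathcal M_p$ is at least $cn^{-(4p-8)/(5p-4)}$.
\end{itemize}
\end{thm}

At $p=3$ the classical bound $8\tau\int|\sigma|^3$ is uniformly bounded, and yet the rate $n^{-1/4}$ fails. The bound in (iii) exceeds $r_n^2$ by a power of $n$. It applies to multiscale, kernel, pre-averaging and spectral estimators with any nonrandom tuning.

\medskip\noindent
{\bf Multifractal clocks:} Let $X$ be fixed, let $\mu=dA$ be nonzero on $[0,1]$, and let $\mathcal D_j$ denote the dyadic intervals of length $2^{-j}$. Assume that for each $q\in[1,2]$ the limit
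\[
\kappa(q)=-\lim_{j\to\infty}\frac1j\log_2\sum_{I\in\mathcal D_j}\mu(I)^q
\]
exists a.s.\ and is nonrandom. The function $\kappa$ is concave and nondecreasing, with $0\le\kappa(q)\le q-1$. It is therefore continuous, and there is a unique $s\in[0,1/2]$ with
\[
\kappa(2-s)=s.
\]
A related equation gives the spectral dimension of Krein--Feller operators \cite{KN}.

The main example is the model of \cite{MFC}, a Brownian motion run in the time of an independent log-normal cascade. Each dyadic interval $I$ carries a weight $Z_I=\exp(\gamma\xi_I-\gamma^2/2)$, where the $\xi_I$ are i.i.d.\ standard normal, $\gamma=\sqrt{2\lambda\log2}$ and $0<\lambda<1$. The measure $\mu$ is the weak limit of the densities $t\mapsto\prod_{I\ni t,\,2^{-j}\le|I|<1}Z_I$. By \cite{OW} (see also \cite[Theorem 1]{BGHM}),
\[
\kappa(q)=(q-1)(1-\lambda q)\quad\text{for }q\le\lambda^{-1/2},\qquad
\kappa(q)=q(1-\sqrt\lambda)^2\quad\text{for }q\ge\lambda^{-1/2}.
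\]
Solving for $s$ reveals a phase transition:
\[
s=\begin{cases}
\dfrac{3\lambda-2+\sqrt{\lambda^2-8\lambda+4}}{2\lambda},&\lambda\le6-4\sqrt2,\\[3mm]
\dfrac{2(1-\sqrt\lambda)^2}{1+(1-\sqrt\lambda)^2},&\lambda\ge6-4\sqrt2.
\end{cases}
\]
In particular, $s<1/2$ for every $\lambda>0$.

\begin{thm}[Multifractal clocks]\label{mf}
Let $\delta>0$.
\begin{itemize}
\item[(i)] Almost surely $\Gamma=n^{-s+o(1)}$. Under (S) and with $n/2<K\le n$, we have $\max_i|\hat A_i-A_{t_i}|=o_{\PP}(n^{-s/2+\delta})$.
\item[(ii)] In the cascade model with (G), even if $\lambda$ is known, every sequence of estimators satisfies $\limsup_n\PP(|T_n-A_1|\le n^{-s/2-\delta})\le3/4$.
\end{itemize}
\end{thm}

\begin{appendices}

\section{Convergence Rates of $\hat A$ and $\hat\sigma^2$}\label{app.a}

\subsection{Preliminary Results and Notation}

The optimal partition in $\Gamma_K$ depends on the future, so it cannot enter a martingale argument. We replace it by an adapted sequence modelled on the variance recursion of the Kalman filter:
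\[
P_0^+=0,\qquad P_i=P_{i-1}^++a_i,\qquad P_i^+=(1-g(P_i))P_i.
\]
Write $a(i-k,i]=a_{i-k+1}+\dots+a_i$ and $e_i=F_i-X_{t_i}$. BDG stands for the Burkholder--Davis--Gundy inequality.

\begin{lem2}\label{ric}
For every $K\ge1$:
\begin{itemize}
\item[(i)] $\sum_ia_iP_i\le13\,\Gamma_K$ and $\sum_i\Phi(P_i)\le26\,\Gamma_K$;
\item[(ii)] $a(i-k,i]\wedge v_k\le4P_i$ for all $i$ and $k$.
\end{itemize}
\end{lem2}

\begin{proof}
(i) Let $\Psi=\sum a_iP_i$. We have $P_i^2-(P_{i-1}^+)^2\le2a_iP_i$ and $P_i^2-(P_i^+)^2\ge\Phi(P_i)$. The total decrease cannot exceed the total increase. Hence $\sum\Phi(P_i)\le2\Psi$, and the sequence $P_i^2$ has total variation at most $4\Psi$.

For a block $B$, the first bound in (\ref{phi}) gives $\min_BP_i^2\le v_{|B|}^2+4\sum_B\Phi(P_i)$. For the optimal partition we obtain $\sum_B\max_BP_i^2\le\Gamma_K+12\Psi$. By the Cauchy--Schwarz inequality,
\[
\Psi\le\sum_Ba(B)\max_BP_i\le\sqrt{\Gamma_K(\Gamma_K+12\Psi)},
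\]
and so $\Psi\le13\,\Gamma_K$.

(ii) Whenever $P_j\le v_k$, the factor $1-g(P_j)$ is at least $1-1/(2k)$. A product of at most $k$ such factors is at least $1/2$. So if $P_j\le v_k$ for all $i-k<j\le i$, then $P_i\ge a(i-k,i]/2$. Otherwise start from the last $j\le i$ with $P_j>v_k$. Since $P_j^+\ge v_k/2$, we get $P_i\ge v_k/4$.
\end{proof}

\begin{lem2}\label{filter}
The forecasts $F_i$ of Section \ref{sec.est} satisfy
\[
\E\sum_i\Phi(e_i^2)\le C\Big(\E\Gamma_K+nK^{-3}+(k_0-1)^3\E\sum_ia_i^3\Big).
\]
\end{lem2}

\begin{proof}
Fix $i$ and let $k$ run through the dyadic numbers in $[k_0,K]$. Let $\bar\epsilon_k$ be the average $\bar Y_{i,k}$ computed from the noise alone, and put
\[
o_k=\max_{i-k\le j<i}|X_{t_j}-X_{t_{i-1}}|,\qquad\zeta=\max_k\big(|\bar\epsilon_k|-24\sqrt{v_k}\big)^+.
\]
Both kinds of average are monotone and commute with shifts. Thus $|\bar Y_{i,k}-x|\le o_k+|\bar\epsilon_k|$ for $x=X_{t_{i-1}}$. After the projection at scale $k$, the distance to $x$ is at most $o_k+48\sqrt{v_k}+\zeta$. Every later interval $I$ has $\operatorname{dist}(x,I)\le o_k+\zeta$, and the projection of a point $y$ onto $I$ is within $\max\{|y-x|,\operatorname{dist}(x,I)\}$ of $x$. Therefore
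\begin{equation}\label{edec}
|e_i|\le49\sqrt R+\zeta+|X_{t_i}-X_{t_{i-1}}|,\qquad R=\min_k(o_k^2\vee v_k).
\end{equation}

(a) \emph{The noise.} For $u\ge8$,
\[
\PP(|\bar\epsilon_k|>u\sqrt{v_k})\le(8/u)^{8\ell_k}.
\]
Under (S) the left side is at most $2e^{-u^2\ell_k/2}$, which suffices. Under (V), conditionally on $\mathcal F_\infty$, the $b_k$ means are independent with variance at most $b_k/k\le16v_k$. At least half of them must exceed $u\sqrt{v_k}$ in modulus, which has probability at most $2^{b_k}(16/u^2)^{b_k/2}=(8/u)^{b_k}$. Integrating over $u\ge24$ gives
\[
\E\Phi(\zeta^2)\le\E\zeta^6\le C\sum_kv_k^3\,3^{-8\ell_k}\le C\sum_k\frac{\ell_k^3}{k^3}\Big(\frac kK\Big)^8\le CK^{-3}.
\]

(b) \emph{The oscillation.} Consider the least $k$ with $o_k^2>v_k$. If there is none, then $R\le v_K=1/K$. If $k=k_0$, then $R\le o_{k_0}^2$. Otherwise $R\le v_{k/2}\le4v_k$. Hence
\[
\Phi(R)\le K^{-3}+o_{k_0}^6+64\sum_k\Phi(v_k)1\{o_k^2>v_k\}.
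\]
Start $X$ at $t_{i-k}$ and stop it when its clock has advanced by $v_k$. Markov's inequality and BDG for the eighth moment, followed by Lemma \ref{ric}(ii), give
\[
\PP(o_k^2>v_k)\le C\E\big(1\wedge a(i-k,i]/v_k\big)^4\le C\E(1\wedge P_i/v_k)^4.
\]
By (\ref{phi}), $\Phi(v_k)(1\wedge P_i/v_k)^4\le\Phi(P_i)\min\{(v_k/P_i)^2,P_i/v_k\}$ when $P_i>0$. Since $v_{2k}\le v_k/2$, the sum over $k$ is at most $C\Phi(P_i)$. Applying BDG to $o_{k_0}$ as well, we find
\[
\E\Phi(R)\le C\Big(K^{-3}+\E\Big(\sum_{i-k_0<j<i}a_j\Big)^3+\E\Phi(P_i)\Big).
\]

Finally, $\E\Phi((X_{t_i}-X_{t_{i-1}})^2)\le C\E a_i^2$ and $\sum a_i^2\le\Gamma_K$. Insert these bounds in (\ref{edec}), sum over $i$ and use Lemma \ref{ric}(i).
\end{proof}

\subsection{Proofs for Estimation of $A$ and $\sigma^2$}

The next result is the main step. It shows that the recursion (\ref{track}) finds the right speed without knowing the clock.

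\begin{prop2}\label{lyap}
Assume (V). Let $K\ge1$, let $F_i$ be any function of $Y_1,\ldots,Y_{i-1}$, and define $H_i$ by (\ref{track}). Put $\mathcal E=\E\Gamma_K+\E\sum_i\Phi(e_i^2)$. Then
\[
\E\Big[\int_0^{t_n}D^2dA+\sum_iu_i^2+\sum_i\Phi\big((D_i^+)^2\big)+\sup_{t\le t_n}D_t^4\Big]\le C\mathcal E,
\]
and $\E\max_i(\hat A_i-A_{t_i})^2\le C\mathcal E$.
\end{prop2}

\begin{proof}
Assume $\mathcal E<\infty$. We work in the filtration $\mathcal F_t\vee\sigma(U_1,\ldots,U_n)$, in which $X$ is still a local martingale and $D$ is adapted. Let $p_t=P_i^++A_t-A_{t_i}$, where $t_i$ is the last observation time not exceeding $t$. We use the Lyapunov function
\[
V(x,p)=x^4-7x^2p+13p^2,
\]
which is nonnegative since $7^2<4\cdot13$. Between observation times, It\^o's formula gives
\begin{equation}\label{ito}
dV(D,p)=(19p-D^2)\,dA+\partial_xV(D,p)\,dX.
\end{equation}
We claim that the jump at $t_i$ satisfies
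\begin{equation}\label{jump}
V(D_i^+,P_i^+)-V(D_i^-,P_i)\le-\tfrac1{16}\Phi\big((D_i^-)^2\big)+C\Phi(e_i^2)+C\Phi(P_i).
\end{equation}
Drop the index and write $x=D_i^-$ and $z=e^2\vee P$. Then $u=g((x+e)^2)(x+e)$ and $D^+=x-u$.

Suppose first that $x^2\le140z$. Then $|u|\le Cg(z)\sqrt z$ and $P-P^+\le g(z)z$. On the segment joining the two arguments of $V$ we have $|\partial_xV|\le Cz^{3/2}$ and $|\partial_pV|\le Cz$. So the jump is at most $C\Phi(z)$. As $\Phi(x^2)\le C\Phi(z)$, this proves (\ref{jump}).

Now let $x^2>140z$ and put $\theta=u/x$. Since $|e|\le|x|/2$, we have $g(x^2)/8\le\theta\le3/4$. In particular $g(P)\le8\theta$. The term $13p^2$ decreases, so the jump is at most
\[
-x^4\big(1-(1-\theta)^4\big)+7x^2P\big(1-(1-\theta)^2(1-g(P))\big)\le-\theta x^4+70\,\theta x^2P\le-\frac{\theta x^4}2.
\]
This is at most $-\Phi(x^2)/16$, which proves (\ref{jump}).

Add (\ref{ito}) and (\ref{jump}) up to a localizing time and take expectations. We have $V\ge0$, $V(0,0)=0$ and $\int_0^{t_n}p\,dA\le\sum a_iP_i$. Lemma \ref{ric}(i) and monotone convergence therefore yield
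\begin{equation}\label{key}
\E\int_0^{t_n}D^2dA+\frac1{16}\E\sum_i\Phi\big((D_i^-)^2\big)\le C\mathcal E.
\end{equation}
By (\ref{phi}), $u^2\le\Phi((x+e)^2)$. Also $D^+=(1-\bar g)x-\bar ge$, with $\bar g=g((x+e)^2)$, is a convex combination of $x$ and $-e$. So (\ref{key}) bounds the second and third terms of the claim.

For the supremum, convexity gives $(D^+)^4-x^4\le\bar g\,(e^4-x^4)\le4\Phi(e^2)$. By It\^o's formula,
\[
D_t^4\le4\int_0^tD_-^3\,dX+6\int_0^{t_n}D^2dA+4\sum_i\Phi(e_i^2),\qquad t\le t_n.
\]
Stop at $t_n$ or when the stochastic integral reaches $\pm m$. Let $y_m$ be the expectation of $\sup D^4$ up to that time, which is finite. BDG, the Cauchy--Schwarz inequality and (\ref{key}) give $y_m\le C\sqrt{y_m\mathcal E}+C\mathcal E$. Hence $y_m\le C\mathcal E$, and we let $m\to\infty$.

The last assertion follows from Lemma \ref{ident} and Doob's inequality. For $\sum u_j\epsilon_j$ we apply the latter conditionally on $\mathcal F_\infty$, since $u_j$ is then a function of $U_1,\ldots,U_{j-1}$.
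\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Proposition \ref{lyap} and Lemma \ref{filter} give (\ref{oracle}). For (\ref{univ}), use $k_0=1$, Lemma \ref{gam}(i) and $nK^{-3}\le8n^{-2}\le8\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimax}(ii)]
Take $K=1$ and compute $P_i$ from the given numbers $a_i$. If $P_i=0$, then $X'_{t_i}=0$ and we put $F_i=0$. Otherwise let $F_i$ be the mean of the preceding $k=1\vee\lfloor1/(5P_i)\rfloor$ observations. Then $1/k\le10P_i$. Moreover $a(i-k,i]\le4P_i$, trivially if $k=1$ and by Lemma \ref{ric}(ii) otherwise. For every $X'\in\mathcal U(X)$, BDG now gives $\E e_i^6\le CP_i^3$. By (\ref{phi}),
\[
\E\Phi(e_i^2)\le\Phi(P_i)\big(1+\E e_i^6/P_i^3\big)\le C\Phi(P_i).
\]
Use Lemma \ref{ric}(i), and apply Proposition \ref{lyap} to $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spot}]
Constants may depend on $Q$. By Lemma \ref{filter} and (\ref{lpbound}) below with $p=4$, we have $\mathcal E\le Cn^{-1/2}$. Write $\hat A-A=M+\rho$, where $M$ linearly interpolates the sum of the two martingales in Lemma \ref{ident}. Each of them has orthogonal increments, so Proposition \ref{lyap} gives $\E(\int\psi_k\,dM)^2\le C\mathcal E$ for all $k$.

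We have $\rho(0)=0$ and $\E\rho(1)^2\le C\mathcal E$. On $[t_{i-1},t_i]$ we have $|\rho|\le(D_{i-1}^+)^2+(D_i^+)^2+a_i$. By (\ref{phi}), $x^2\le K^{-2}+4K\Phi(x)$, and hence
\[
\E\|\rho\|_2^2\le C(K^{-2}+K\mathcal E/n)\le C/n.
\]
Partial integration and Bessel's inequality for the sine system give
\[
\E\sum_{k=0}^N\Big(\int\psi_k\,d\rho\Big)^2\le CN\E\rho(1)^2+CN^2\E\|\rho\|_2^2\le CNn^{-1/2}.
\]
Parseval's identity completes the proof.
\end{proof}

\section{Proofs for the Examples}\label{app.b}

\begin{proof}[Proof of Theorem \ref{lp}]
(i) We may assume $p\le4$. By (\ref{oracle}) it suffices to show that
\begin{equation}\label{lpbound}
\Gamma_K+nK^{-3}+\log^3n\sum_ia_i^3\le Cr_n^2.
\end{equation}
Clearly $nK^{-3}\le8n^{-1/2}\le Cr_n^2$. Let $w(B)$ be the integral of $|\sigma|^p$ over the block $B$. H\"older's inequality gives
\begin{equation}\label{hold}
a(B)^p\le w(B)^2(|B|/n)^{p-2}.
\end{equation}
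For singletons this yields $\max a_i\le Cn^{-(p-2)/p}$ and $\sum a_i^2\le Cn^{-2(p-2)/p}\le Cr_n^2$. This settles the cubic term. By Lemma \ref{gam}(ii), it remains to bound the sum of $x^2$ over $B\in\pi_K$, where $x=a(B^-)>0$.

Since $x<v_{|B^-|}$, we have $|B^-|\le L(x)/x$. So (\ref{hold}) implies
\[
x^{p-1}\le w(B)\,(L(x)/n)^{(p-2)/2}.
\]
If $p\le3$, use $L(x)\le C\log n$, raise to the power $2/(p-1)\ge1$ and sum. If $p>3$, the blocks with $x\le n^{-1/2}$ contribute at most $A_1n^{-1/2}$. For the others put $y=x\sqrt n\ge1$. Then
\[
x^2\le w(B)\,n^{-1/2}\,y^{3-p}(1+\log y)^{(p-2)/2}\le Cw(B)\,n^{-1/2},
\]
and (\ref{lpbound}) follows.

(ii) For $p>3$, apply Theorem \ref{minimax}(i) and Lemma \ref{gam}(iii) to a small constant $\sigma$. For $p\le3$, the model of Lemma \ref{burst} belongs to $\mathcal M_p$ as soon as $(2\Lambda n)^{p/2}k^{1-p}/n\le Q$. The least such $k$ is of order $\Lambda^{p/(2p-2)}n^{(p-2)/(2p-2)}=o(\sqrt n)$, and then $d=\Lambda/k\asymp r_n$.

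(iii) Write $T=\sum_{i,j}G_{ij}(Y_i-Y_{i-1})(Y_j-Y_{j-1})$ plus an affine term, with $G$ symmetric. Let $R$ be its maximal risk. The data are centered Gaussian, so the linear term has mean zero and can only increase the variance. Comparing the biases at $\sigma=0$ and at a small constant $\sigma$ gives $|n^{-1}\sum G_{ii}-1|\le C\sqrt R$. We may therefore assume $\sum G_{ii}^2\ge n/4$.

Put $\partial G_{ij}=G_{ij}-G_{i+1,j}-G_{i,j+1}+G_{i+1,j+1}$. The variance at $\sigma=0$ shows that $\sum_{i,j<n}(\partial G_{ij})^2\le R$. Partition the sample into blocks with $k\le|B|\le2k$. For each block, $\mathcal M_p$ contains a clock of mass $d\asymp(k/n)^{1-2/p}$ spread evenly over it. The variance at this clock shows that $\sum_{B\times B}G_{ij}^2\le CRk^2/d^2$. For $i,j,l\in B$,
\[
|G_{ii}|\le|G_{ij}|+|G_{li}|+|G_{lj}|+\sum_{B^-\times B^-}|\partial G|.
\]
Square, average over $j$ and $l$, and sum over $i$ and $B$. We obtain
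\[
\frac n4\le C\sum_B\Big(\frac1k\sum_{B\times B}G_{ij}^2+k^3\sum_{B^-\times B^-}(\partial G_{ij})^2\Big)\le CR\Big(\frac n{d^2}+k^3\Big).
\]
Now choose $k\asymp n^{(3p-4)/(5p-4)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mf}]
(i) An interval with length in $(2^{-j-1},2^{-j}]$ is covered by two members of $\mathcal D_j$, and each member meets a bounded number of disjoint intervals of such lengths. So, uniformly over disjoint families of intervals of length at least $1/n$,
\[
\sum_I\mu(I)^{2-s}|I|^{-s}\le C\sum_{j\le\log_2n}2^{js}\sum_{I\in\mathcal D_j}\mu(I)^{2-s}=n^{o(1)}.
\]
The intervals given by $B^-$ for $B\in\pi_1$, and those given by single indices, satisfy $\mu(I)\le(1\vee A_1)/(n|I|)$. Lemma \ref{gam}(ii) thus gives $\Gamma\le n^{-s+o(1)}$.

For the converse, take $q\in(1,2)$ at which $\kappa$ has a derivative $\eta$, and a small $\varepsilon>0$. Let
\[
\mathcal I_j=\{I\in\mathcal D_j:|\log_2\mu(I)+j\eta|\le j\varepsilon\}.
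\]
For small $\theta>0$, the other intervals contribute to $\sum_{\mathcal D_j}\mu(I)^q$ at most
\[
2^{j\theta(\eta-\varepsilon)}\sum_{\mathcal D_j}\mu(I)^{q+\theta}+2^{-j\theta(\eta+\varepsilon)}\sum_{\mathcal D_j}\mu(I)^{q-\theta}.
\]
By differentiability this is at most $2^{-j(\kappa(q)+\theta\varepsilon/2)}$ for large $j$, which is negligible. Hence $|\mathcal I_j|\ge2^{j(q\eta-\kappa(q)-3\varepsilon)}$ for large $j$.

Take $j=\lceil\log_2n/(1+\eta-3\varepsilon)\rceil$. The number $((2-q)\eta+\kappa(q))/(1+\eta)$ lies between $2-q$ and $\kappa(q)$, so it tends to $s$ as $q\to2-s$. Points of differentiability are dense. We can therefore fix $q$ and $\varepsilon$ such that, a.s.\ for large $n$,
\begin{equation}\label{count}
|\mathcal I_j|\,2^{-2j(\eta+3\varepsilon)}\ge n^{-s-\delta}.
\end{equation}
Every $I\in\mathcal I_j$ has $n|I|\mu(I)\le1$. Lemma \ref{gam}(iv) then gives $2\Gamma\ge n^{-s-\delta}$. As $\delta$ is arbitrary, $\Gamma=n^{-s+o(1)}$. The rate of $\hat A$ follows from Remark \ref{rem.prob}.

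(ii) Keep this notation. Here $\eta\ge(1-\sqrt\lambda)^2$, so we may assume $2\varepsilon\le\eta$. On $I\in\mathcal D_j$ write $\mu=Z_I\nu$, where the measure $\nu$ is independent of $\xi=(\xi_I)_{I\in\mathcal D_j}$. Put
\[
\mathcal J=\{I\in\mathcal D_j:|\log_2\nu(I)+j\eta|\le2j\varepsilon\},\qquad b=c_1(1\vee|\mathcal J|)^{-1/2}.
\]
Let $\mu^+$ arise from $\mu$ by adding $b$ to $\xi_I$ for all $I\in\mathcal J$. With probability tending to one, $|\log_2Z_I|\le j\varepsilon$ for all $I\in\mathcal D_j$. Then $\mathcal J\supset\mathcal I_j$, and by (\ref{count})
\begin{equation}\label{sep}
\mu^+[0,1]-\mu[0,1]\ge\gamma b\,|\mathcal J|\,2^{-j(\eta+3\varepsilon)}\ge cn^{-(s+\delta)/2}.
\end{equation}

Let $\PP$ be the true law of $(\nu,\xi,Y)$. Define $\mathbb Q$ by keeping the law of $\nu$, giving $\xi_I$ mean $-b$ for $I\in\mathcal J$, and drawing $Y$ from $\PP_{\mu^+}$. Then $(Y,\mu^+)$ has the same law under $\mathbb Q$ as $(Y,\mu)$ has under $\PP$. For $I\in\mathcal J$ we have $\E_{\mathbb Q}(\mu(I)\mid\nu)\le\nu(I)$ and $(n2^{-j}+1)\nu(I)\le2$. The chain rule and Lemma \ref{kl} give
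\[
\KL(\mathbb Q\,\|\,\PP)\le\frac{c_1^2}2+\frac34\E\big[|\mathcal J|(e^{\gamma b}-1)^2\big]\le\frac12
\]
for small $c_1$. So the total variation distance is at most $1/2$.

Let $p_n$ be the probability in the statement. Under $\PP$, the estimator $T_n$ is within $n^{-s/2-\delta}$ of $\mu[0,1]$ with probability $p_n$, and within the same distance of $\mu^+[0,1]$ with probability at least $p_n-1/2$. By (\ref{sep}) these events are asymptotically disjoint. Hence $2p_n-1/2\le1+o(1)$.
\end{proof}

\end{appendices}

\end{document}
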